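\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\RP{{\mathbb{RP}}}
\def\cO{{\mathcal O}}
\def\rH{{\mathrm H}}
\def\CH{\mathrm{CH}}
\def\Pic{\mathrm{Pic}}
\def\IJ{\mathrm{IJ}}
\def\AJ{\mathrm{AJ}}
\def\cl{\mathrm{cl}}

\title[Rational real models]{Intermediate Jacobians and rational real models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

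\begin{abstract}
By a theorem of Biswas and Huisman, a closed surface has at most one rational real algebraic model. We show that the $n$-torus has a continuum of rational models for every $n\ge 3$, and so does $\RP^n$ when $n\ge 4$ and $n+1$ is not a power of $2$. In dimension three, we prove a Torelli theorem for birational diffeomorphisms of quadric surface bundles.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $M$ be a closed connected $C^\infty$ manifold. A {\em rational model} of $M$ is a smooth projective variety $X$ over $\bR$, birational over $\bR$ to projective space, whose real locus $X(\bR)$ is diffeomorphic to $M$. Two models are {\em isomorphic} if they are related by a {\em birational diffeomorphism}, i.e., a birational map which, together with its inverse, is defined at all real points.

The existence of rational models is the subject of the Nash conjecture. By Comessatti \cite{Com}, the surfaces admitting one are the sphere, the torus, and the nonorientable surfaces. For threefolds, there are strong restrictions due to Koll\'ar \cite{Kol}; see \cite{Man-survey} for a survey. Here we are concerned with {\em uniqueness}. This was known for $S^2$, $T^2$, $\RP^2$, and the Klein bottle when Mangolte asked how complicated a surface has to be to acquire a second rational model \cite{Man}. Biswas and Huisman showed that this never happens \cite{BH}. We prove that uniqueness fails from dimension three on, already for tori, and from dimension four on, for projective spaces.

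Other nonuniqueness results, and the usual invariants, do not decide this:
\begin{itemize}
\item Every closed manifold of positive dimension has uncountably many algebraic models \cite{BK91}. These are distinguished by their function fields, which are of no use for rational models.
\item The noncompact surface $\bR^2$ has infinitely many rational models \cite{BD}. These are distinguished by the geometry of the boundary.
\item Groups of algebraic cohomology classes on $X(\bR)$ \cite[Chapters 11 and 12]{BCR}, and the image of the cohomology of $X(\bC)$ \cite{Ozan}, take only countably many values on a given manifold.
\item The intermediate Jacobian of a threefold is not an invariant: it changes when a curve without real points is blown up.
\end{itemize}

\subsection*{Main results and constructions}
In Sections~\ref{sect:corr} and \ref{sect:ess} we single out the Hodge substructures in the cohomology of $X(\bC)$ that are detected by the real locus, and show that a birational diffeomorphism cannot remove them. Applying this to quadric bundles and to blowups, we obtain:

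\begin{theorem}[Corollaries~\ref{coro:products} and \ref{coro:blowups}, Theorem~\ref{thm:odd}]
\label{thm:main}
Each of the following manifolds has a continuum of pairwise nonisomorphic rational models:
\begin{enumerate}
\item $F\times S^1\times M$, where $F$ is any surface with a rational model and $M$ is any manifold with a rational model, possibly a point;
\item $\RP^n$, where $n\ge 4$ and $n+1$ is not a power of $2$.
\end{enumerate}
In particular, the torus $T^n$ has a unique rational model if and only if $n\le 2$, and $\RP^{2m}$ has a unique rational model if and only if $m\le 1$.
\end{theorem}

In dimension three, the models are explicit and we solve the isomorphism problem for them. Let $f$ be a real binary form of degree $4e$, positive definite and without multiple roots. Consider the quadric surface bundles over $\bP^1$
\[
X_f^{\pm}:\quad x_1^2+x_2^2\pm x_3^2=f(t_0,t_1)\,y^2 .
\]
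Then $X_f^+$ is a rational model of $S^2\times S^1$, and $X_f^-$ is a rational model of $T^3$.

\begin{theorem}[Theorem~\ref{thm:torelli}]
Let $f,g$ be such forms, of degree at least $8$, and fix the sign. Then $X_f^\pm$ and $X_g^\pm$ are isomorphic models if and only if $f$ and $g$ are $\mathsf{GL}_2(\bR)$-equivalent.
\end{theorem}

Thus rational models of $T^3$, and of $S^2\times S^1$, depend on arbitrarily many parameters.

The obstruction also applies to regular maps that are not birational. Recall that every loop in a rational model is homotopic to a regular one \cite{BK99}; see \cite{Ban} for the corresponding subgroups of the higher homotopy groups. These subgroups can be of infinite index:

\begin{theorem}[Theorem~\ref{thm:odd}]
Let $n\ge 5$ be odd, with $n+1$ not a power of $2$. There is a continuum of rational models of $\RP^n$ such that every regular map between two distinct ones has degree $0$, and every regular map from the standard sphere $S^n$ to any of them is null-homotopic.
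\end{theorem}

We make no claim about spheres, or about $\RP^n$ with $n+1$ a power of $2$; in particular, we do not know whether $S^3$ or $\RP^3$ has a second rational model.

\section{Regular maps and correspondences}
\label{sect:corr}

Throughout, varieties are defined over $\bR$, and rational means rational over $\bR$. For a smooth projective $X$, we write $\rH^k(X,-)$ for the singular cohomology of $X(\bC)$, and $c$ for complex conjugation. The Hodge structure $\rH^k(X,\bQ)$ is polarizable, hence a finite direct sum of simple ones, which we call its {\em constituents}.

\subsection*{Codimension-two cycles}
Assume that $X$ is rational. Then $\rH^{3,0}(X)=0$, and the intermediate Jacobian $\IJ(X)$ attached to $\rH^3(X,\bZ)$ is a complex abelian variety. Let $\CH^2(X)_{\rm hom}$ be the group of classes of codimension-two cycles on $X$, over $\bR$, with trivial image in $\rH^4(X,\bZ)$. We have the Abel--Jacobi map and the Borel--Haefliger class map \cite{BoHa}
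\[
\AJ:\CH^2(X)_{\rm hom}\to \IJ(X),\qquad
\cl_\bR:\CH^2(X)\to \rH^2(X(\bR),\bZ/2).
\]
The latter is defined for all smooth quasi-projective varieties, commutes with pullbacks, and sends a smooth subvariety to the Poincar\'e dual of its real locus. The following is well known; cf.\ \cite{BW} for threefolds.

\begin{lemma}
\label{lemm:inj}
If $X$ is rational, then $\AJ$ is injective.
\end{lemma}

\begin{proof}
This holds for $\bP^n$. By weak factorization over $\bR$ \cite{AKMW}, it suffices to check that the kernel is unchanged by a blowup with smooth center $Z$. If $Z$ has codimension two, then $\CH^2$, $\rH^4$, and $\IJ$ acquire the direct summands
\[
\Pic(Z),\quad \rH^2(Z,\bZ),\quad \Pic^0(Z_\bC),
\]
compatibly with the cycle class and Abel--Jacobi maps, and $\Pic(Z)\to\Pic(Z_\bC)$ is injective by Hilbert's Theorem 90. If $Z$ has higher codimension, the new summand of $\CH^2$ is $\CH^0(Z)$, which injects into the new summand $\rH^0(Z,\bZ)$ of $\rH^4$.
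\end{proof}

\subsection*{Correspondences}
Let $X,X'$ be smooth projective varieties with real points. A {\em regular map} $\phi:X(\bR)\to X'(\bR)$ is a rational map defined on a Zariski open $U\subset X$ containing $X(\bR)$. By Hironaka, there are morphisms
\begin{equation}
\label{eqn:roof}
X\stackrel{p}{\longleftarrow}W\stackrel{q}{\longrightarrow}X',\qquad q=\phi\circ p,
\end{equation}
with $W$ smooth projective, and $p$ birational and an isomorphism over $U$. Put
\[
\phi^\sharp:=p_*q^*.
\]
On cohomology, this is a morphism of integral Hodge structures commuting with $c^*$. For rational $X,X'$, it also acts on $\CH^2_{\rm hom}$ and on $\IJ$, and commutes with $\AJ$.

\begin{lemma}
\label{lemm:compat}
For $\alpha\in \rH^k(X',\Lambda)$, with $\Lambda=\bZ$ or $\bQ$, and $z\in \CH^2(X')$, we have
\[
(\phi^\sharp\alpha)|_{X(\bR)}=\phi^*(\alpha|_{X'(\bR)}),\qquad
\cl_\bR(\phi^\sharp z)=\phi^*\cl_\bR(z).
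\]
\end{lemma}

\begin{proof}
Proper pushforward commutes with restriction to open subsets. Thus the restrictions of $\phi^\sharp\alpha$ and $\phi^\sharp z$ to $U$ are the pullbacks of $\alpha$ and $z$ under the morphism $U\to X'$. It remains to note that $U(\bR)=X(\bR)$.
\end{proof}

We will also use Arnold's lemma \cite{Arn}, see \cite{DK}: for $n=\dim X$ and $\alpha\in \rH^n(X,\bZ)$,
\begin{equation}
\label{eqn:arnold}
\langle \alpha\cup c^*\alpha,[X(\bC)]\rangle\equiv\langle \alpha,[X(\bR)]\rangle \pmod 2,
\end{equation}
where $[X(\bR)]$ is the fundamental class modulo $2$.

\section{Essential Hodge structures and obstructions}
\label{sect:ess}

\subsection*{The obstruction}

\begin{definition}
Let $X$ be a smooth projective rational variety of dimension $n$. A Hodge substructure $V\subseteq \rH^k(X,\bQ)$ is {\em essential} if one of the following holds:
\begin{itemize}
\item[(E1)] the restriction $V\to \rH^k(X(\bR),\bQ)$ is nonzero;
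\item[(E2)] $k=n$, and there is an $\alpha\in\rH^n(X,\bZ)$ with image in $V$ such that $\langle\alpha,[X(\bR)]\rangle$ is odd;
\item[(E3)] $k=3$, and there is a $z\in\CH^2(X)_{\rm hom}$ such that $\cl_\bR(z)\neq0$ and $\AJ(z)$ lies in the abelian subvariety of $\IJ(X)$ defined by $V$.
\end{itemize}
\end{definition}

Properties (E1) and (E3) are preserved by pullback to $X\times Y$, for any smooth projective rational $Y$.

\begin{theorem}
\label{thm:obstruction}
Let $\phi:X(\bR)\to X'(\bR)$ be a birational diffeomorphism of smooth projective rational varieties, and let $V\subseteq\rH^k(X',\bQ)$ be essential. Then $\phi^\sharp(V)\ne0$. In particular, $V$ and $\rH^k(X,\bQ)$ have a common constituent.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lemm:compat}. In case (E1), $\phi^\sharp(V)$ has nonzero restriction to $X(\bR)$. In case (E2), $\phi^\sharp\alpha$ is odd on $[X(\bR)]$, so it is not torsion, by \eqref{eqn:arnold}. In case (E3), we have $\cl_\bR(\phi^\sharp z)\ne0$, so that
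\[
\phi^\sharp\AJ(z)=\AJ(\phi^\sharp z)\neq0,
\]
by Lemma~\ref{lemm:inj}. Thus $\phi^\sharp$ does not vanish on the abelian subvariety defined by $V$.
\end{proof}

\begin{corollary}
\label{coro:count}
Let $X_i$, $i\in I$, be rational models of $M$, with essential Hodge substructures $V_i$. Assume that
\begin{itemize}
\item $I$ has the cardinality of the continuum,
\item every simple Hodge structure is a constituent of $V_i$ for at most countably many $i$.
\end{itemize}
Then the $X_i$ represent a continuum of isomorphism classes.
\end{corollary}

\begin{proof}
The cohomology of a given model has finitely many constituents. By Theorem~\ref{thm:obstruction}, this model is isomorphic to $X_i$ for at most countably many $i$.
\end{proof}

\subsection*{Threefolds}
In dimension three, $\IJ(X)$ is principally polarized, and we can combine Theorem~\ref{thm:obstruction} with the method of Clemens--Griffiths \cite{CG}. For its refinements by cycle-theoretic data, in the rationality problem over nonclosed fields, see \cite{HT-cycle} and \cite{BW}.

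\begin{proposition}
\label{prop:three}
Let $\phi:X(\bR)\to X'(\bR)$ be a birational diffeomorphism of smooth projective rational threefolds. Assume that
\begin{itemize}
\item $\IJ(X)$ and $\IJ(X')$ are indecomposable principally polarized abelian varieties,
\item $\rH^3(X',\bQ)$ is essential.
\end{itemize}
Then $\phi^\sharp:\rH^3(X',\bZ)\to\rH^3(X,\bZ)$ is an isomorphism of polarized Hodge structures, commuting with $c^*$.
\end{proposition}

\begin{proof}
Both morphisms in \eqref{eqn:roof} are birational. Thus $p^*$ and $q^*$ embed the unimodular lattices $\rH^3(X,\bZ)$ and $\rH^3(X',\bZ)$ isometrically into $\rH^3(W,\bZ)$, and exhibit $\IJ(X)$ and $\IJ(X')$ as indecomposable principally polarized factors of $\IJ(W)$. The decomposition into such factors is unique \cite[Section 3]{CG}, so the two sublattices are orthogonal or equal. In the first case $p_*q^*=0$, contradicting Theorem~\ref{thm:obstruction}. In the second case $\phi^\sharp=(p^*)^{-1}q^*$, as required.
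\end{proof}

\section{Quadric surface bundles}
\label{sect:quad}

\subsection*{Geometry}
We call a real binary form $f(t_0,t_1)$ {\em admissible} if it is positive definite, without multiple roots, and of degree $4e$, with $e\ge1$. It can be written as
\[
f=f_1^2+f_2^2,
\]
with real forms $f_1,f_2$ of degree $2e$. For $x=(x_1,\dots,x_a)$, put $|x|^2=\sum x_i^2$, also when the $x_i$ are complex. Let $P_{a,b}\to\bP^1$ be the projective bundle obtained as the quotient of $(\bA^2\setminus 0)\times(\bA^{a+b}\setminus 0)$ by the $\bG_m^2$-action
\[
(\lambda,\mu)\cdot(t_0,t_1;x,y)=(\lambda t_0,\lambda t_1;\lambda^{2e}\mu x,\mu y),\qquad x\in\bA^a,\ y\in\bA^b.
\]
Dividing $x$ by $\sqrt{f(t_0,t_1)}$ defines a diffeomorphism
\begin{equation}
\label{eqn:triv}
P_{a,b}(\bR)\stackrel{\sim}{\longrightarrow}\RP^1\times\RP^{a+b-1}.
\end{equation}

The next two lemmas will also be used in Section~\ref{sect:odd}.

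\begin{lemma}
\label{lemm:class}
Let $a\ge3$ and $b\ge1$ be odd, and put $n=a+b-1$. Let $h\in\bR[t]$ be a polynomial without multiple roots, which has a nonreal root and takes a positive value. Let $X$ be a smooth projective variety containing the smooth locus of
\[
\{|x|^2=h(t)|y|^2\}\subset\bA^1\times\bP^{n}
\]
as a dense open subset, and assume that $X(\bR)$ is orientable. Then the restriction
\[
\rH^n(X,\bQ)\to \rH^n(X(\bR),\bQ)
\]
is nonzero.
\end{lemma}

\begin{proof}
Let $Q\subset\bP^n$ be the quadric $|x|^2=|y|^2$. Its real locus
\[
Q(\bR)=(S^{a-1}\times S^{b-1})/\pm1
\]
is orientable, with Euler characteristic $2$. Its normal bundle in $Q(\bC)$ is isomorphic to its tangent bundle, so that its self-intersection is $\pm2$.

Choose a smooth embedded arc $\gamma:[-1,1]\to\bC$ joining two conjugate nonreal roots of $h$, avoiding the other roots, and meeting $\bR$ only at $\gamma(0)$, transversally, with $h(\gamma(0))>0$. Let $s(\tau)$ be a continuous square root of $h(\gamma(\tau))$, and consider
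\[
[-1,1]\times Q(\bR)\to X(\bC),\qquad (\tau,(x:y))\mapsto(\gamma(\tau),(s(\tau)x:y)).
\]
This is well defined, since singular points of the hypersurface satisfy $|y|^2=0$. On each end, the map factors through $\RP^{b-1}$, of dimension at most $n-3$. It therefore defines an integral $n$-cycle $\Gamma$.

The cycle $\Gamma$ meets $X(\bR)$ only over $\gamma(0)$. Over a small disc $D$ around this point, dividing $x$ by $\sqrt{h(t)}$ identifies
\[
X(\bC),\quad X(\bR),\quad \Gamma
\]
with
\[
D\times Q(\bC),\quad (D\cap\bR)\times Q(\bR),\quad (D\cap\gamma)\times Q(\bR).
\]
Thus $\Gamma\cdot[X(\bR)]=\pm2$, and the Poincar\'e dual of $\Gamma$ has nonzero restriction to $X(\bR)$.
\end{proof}

\begin{lemma}
\label{lemm:generic}
For every $e\ge1$, there is a set $I_e$ of admissible forms of degree $4e$, of the cardinality of the continuum, such that the Jacobians of the double covers of $\bP^1_\bC$ branched along $f=0$, for $f\in I_e$, are simple and pairwise nonisogenous. The same holds for the double covers branched along $t_0t_1f=0$.
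\end{lemma}

\begin{proof}
Admissible forms constitute a nonempty open subset of $\bR^{4e+1}$. Dividing a transcendence basis of $\bR$ into $(4e+1)$-tuples and rescaling its elements by rational numbers, we obtain a continuum of admissible forms whose coefficients, taken all together, are algebraically independent over $\bQ$.

In both cases, each of the resulting curves is generic among double covers of $\bP^1$ of its genus. Its Jacobian is simple: this is clear in genus one, and in higher genus the endomorphism ring is $\bZ$, see, e.g., \cite{Zar}. Suppose that the Jacobians attached to $f\ne g$ are isogenous. Then the first one, with its polarization, is defined over the algebraic closure of the field generated by the coefficients of $g$, as well as over that for $f$. These fields intersect in $\overline{\bQ}$, so its moduli point is algebraic. This contradicts genericity.
\end{proof}

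\subsection*{The main example}
For admissible $f$, consider
\[
X_f^\pm:=\{x_1^2+x_2^2\pm x_3^2=f(t_0,t_1)y^2\}\subset P_{3,1}.
\]
These threefolds are smooth. They are rational, since the projections to $\bP^1$ have the sections $(f_1:f_2:0:1)$ and $(1:0:1:0)$, respectively. By \eqref{eqn:triv},
\[
X_f^+(\bR)\simeq S^2\times S^1,\qquad X_f^-(\bR)\simeq T^3.
\]
The variety of lines in the fibers is geometrically a $\bP^1$-bundle over the curve
\[
C_f^\pm:\quad s^2=\mp f(t_0,t_1),
\]
of genus $2e-1$. The Abel--Jacobi map of this family of lines induces an isomorphism of principally polarized abelian varieties
\begin{equation}
\label{eqn:IJ}
\Pic^0((C_f^\pm)_\bC)\cong\IJ(X_f^\pm),
\end{equation}
see \cite{HT12} and \cite[Lemma 6.2]{CTT}. Since the family is defined over $\bR$, the isomorphism respects the real structures.

\begin{proposition}
\label{prop:ess}
The Hodge structure $\rH^3(X_f^+,\bQ)$ satisfies {\rm (E1)}, and $\rH^3(X_f^-,\bQ)$ satisfies {\rm (E3)}.
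\end{proposition}

\begin{proof}
The first claim is Lemma~\ref{lemm:class}, with $(a,b)=(3,1)$ and $h(t)=f(1,t)$.

A fiber of $X_f^-$ over a real point is isomorphic to $\bP^1\times\bP^1$, over $\bR$. Let $\ell_1,\ell_2$ be real lines in its two rulings. Since $C_f^-$ is geometrically connected, they are algebraically equivalent over $\bC$, and
\[
z:=\ell_1-\ell_2\in\CH^2(X_f^-)_{\rm hom}.
\]
The circles $\ell_1(\bR)$ and $\ell_2(\bR)$ are two of the three factors of $T^3$. Thus $\cl_\bR(z)\neq0$.
\end{proof}

\begin{corollary}
\label{coro:products}
If $M$ has a rational model, then $S^2\times S^1\times M$ and $T^3\times M$ have a continuum of pairwise nonisomorphic rational models.
\end{corollary}

\begin{proof}
Let $Y$ be a rational model of $M$. For $f\in I_e$, the pullbacks of $\rH^3(X_f^\pm,\bQ)$ to $X_f^\pm\times Y$ are essential, by Proposition~\ref{prop:ess}. They are simple and pairwise nonisomorphic, by \eqref{eqn:IJ} and Lemma~\ref{lemm:generic}. Apply Corollary~\ref{coro:count}.
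\end{proof}

\subsection*{Isomorphism criterion}

\begin{theorem}
\label{thm:torelli}
Let $f,g$ be admissible forms of degree at least $8$, and fix the sign. There is a birational diffeomorphism between $X_f^\pm$ and $X_g^\pm$ if and only if $f=g\circ A$, for some $A\in\mathsf{GL}_2(\bR)$.
\end{theorem}

\begin{proof}
If $f=g\circ A$, the two threefolds are isomorphic. Conversely, assume that there is a birational diffeomorphism. The Jacobian of a connected curve is indecomposable, as a principally polarized abelian variety. Thus Propositions~\ref{prop:three} and \ref{prop:ess}, together with \eqref{eqn:IJ}, give an isomorphism of polarized Hodge structures
\[
\rH^1(C_g^\pm,\bZ)\cong\rH^1(C_f^\pm,\bZ)
\]
commuting with $c^*$. The curves are hyperelliptic, of genus at least $3$. By the Torelli theorem \cite[Theorem 12.1]{Milne}, this isomorphism is induced by a unique isomorphism of complex curves; the sign ambiguity is absorbed by the hyperelliptic involution. By uniqueness, it is defined over $\bR$. It descends to a real automorphism of $\bP^1$ taking the roots of $f$ to those of $g$. Thus $f$ is a constant multiple of some $g\circ A$. The constant is positive, and can be absorbed in $A$.
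\end{proof}

\begin{example}
The real intermediate Jacobian alone does not detect that $X_f^+$ is nonstandard. Let $S\subset\bP^3$ be the quadric $u_1^2+u_2^2+u_3^2=u_0^2$. The curve
\[
\{u_0=0,\ f_2u_1=f_1u_2\}\subset S\times\bP^1
\]
is isomorphic to $C_f^+$, and has no real points. Its blowup is a model of $S^2\times S^1$ isomorphic to $S\times\bP^1$, with the same intermediate Jacobian as $X_f^+$. By Theorem~\ref{thm:obstruction}, the model $X_f^+$ is not isomorphic to $S\times\bP^1$.
\end{example}

\section{Quadric bundles of higher dimension}
\label{sect:odd}

Let $n\ge5$ be odd, with $n+1$ not a power of $2$. There is a power of two $N\ge2$ such that $2N<n+1<4N$, and we can write
\[
n+1=a+b,\qquad N<a,b<2N,\qquad a,b\ \text{odd}.
\]

\subsection*{Geometry}
For admissible $f$, consider
\[
Z_f:=\{t_0|x|^2=t_1f(t_0,t_1)|y|^2\}\subset P_{a,b}.
\]
At a singular point, we have $t_0x=0$ and $t_1fy=0$. If this point is real, then either $t_1=0$ and $x=0$, or $t_0=0$ and $y=0$. The derivative in $t_1$, respectively $t_0$, is then nonzero. Thus $Z_f$ is smooth at its real points. Let $X_f\to Z_f$ be a projective resolution which is an isomorphism over the smooth locus.

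Under \eqref{eqn:triv}, $X_f(\bR)=Z_f(\bR)$ becomes the graph of
\[
\RP^n\to\RP^1,\qquad (x:y)\mapsto(|y|^2:|x|^2).
\]
Hence $X_f(\bR)\simeq\RP^n$.

\subsection*{Rationality construction}
The generic fiber of $Z_f\to\bP^1$ has no rational points. However, it is a Pfister neighbor, and we can use the ruling construction of Ahmad--Ohm \cite{AO}.

\begin{proposition}
\label{prop:rat}
The variety $X_f$ is rational.
\end{proposition}

\begin{proof}
Put $K=\bR(t)$ and $h=tf(1,t)$. The form
\[
\pi(w',w'')=|w'|^2-h|w''|^2,\qquad w',w''\in K^N,
\]
is a Pfister form. Separating the first $N$ coordinates of $x$ and of $y$, we write the generic fiber as
\[
\pi(u)+\pi(v)=0,
\]
where $u$ ranges over $K^{2N}$, and $v$ over a coordinate subspace of dimension $a+b-2N$. Set one coordinate of $v$ equal to $1$, and let $L$ be the purely transcendental extension of $K$ generated by the others.

By Pfister's theorem, a Pfister form is isometric to its multiple by any of its nonzero values \cite[Chapter X]{Lam}. Thus an $L$-linear change of variables transforms $\pi(u)$ into $\pi(v)\pi(w)$, and $\bR(X_f)$ is the function field of the affine quadric $\pi(w)=-1$, over $L$. Since $N$ is even and $f(1,t)$ is a sum of two squares, the form $f(1,t)|w''|^2$ is isometric to $|w''|^2$. The equation becomes
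\[
|w'|^2-t|w''|^2=-1,
\]
and can be solved for $t$.
\end{proof}

\subsection*{Regular maps}

\begin{theorem}
\label{thm:odd}
The varieties $X_f$, for $f\in I_e$, are rational models of $\RP^n$. Moreover,
\begin{enumerate}
\item for $f\neq g$ in $I_e$, every regular map $X_g(\bR)\to X_f(\bR)$ has degree $0$; in particular, these models are pairwise nonisomorphic;
\item every regular map $S^n\to X_f(\bR)$ is null-homotopic.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion has been proved. Let $C_f$ be the smooth projective curve $s^2=tf(1,t)$; its real locus is one circle. Let $Q\subset\bP^n$ be the quadric $|x|^2=|y|^2$, and consider
\[
\psi_f:C_f\times Q\dashrightarrow X_f,\qquad ((t,s),(x:y))\mapsto(t,(sx:y)).
\]
At real points of $Q$, both $x$ and $y$ are nonzero. Thus $\psi_f$ is defined at all real points with $t\neq\infty$. Near $t=\infty$, in the chart $t_1=1$, it is given by $(x:t^{2e}s^{-1}y)$, and $t^{2e}s^{-1}$ vanishes at infinity. Hence $\psi_f$ is a regular map.

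A general point of $X_f(\bR)$ has two preimages, both real, exchanged by $(s,x)\mapsto(-s,-x)$. This involution reverses the orientation of $C_f(\bR)$ and, as $a$ is odd, that of $Q(\bR)$. It preserves the orientation of the product, so that $\deg\psi_f=\pm2$.

By Lemma~\ref{lemm:class}, some simple Hodge substructure $V_f\subseteq\rH^n(X_f,\bQ)$ satisfies (E1). Let $Y$ be a smooth projective variety of dimension $n$, with connected oriented real locus. If $\phi:Y(\bR)\to X_f(\bR)$ is a regular map of nonzero degree, then $\phi^\sharp(V_f)\ne0$ by Lemma~\ref{lemm:compat}, so that
\begin{equation}
\label{eqn:const}
V_f\ \text{is a constituent of}\ \rH^n(Y,\bQ).
\end{equation}
We apply this to $\psi_f$. Since
\[
\rH^n(C_f\times Q,\bQ)=\rH^1(C_f,\bQ)\otimes\rH^{n-1}(Q,\bQ),
\]
and $\rH^1(C_f,\bQ)$ is simple, $V_f$ is a Tate twist of $\rH^1(C_f,\bQ)$.

Suppose that there is a regular map $X_g(\bR)\to X_f(\bR)$ of nonzero degree. Applying \eqref{eqn:const} to its composition with $\psi_g$, we find that $C_f$ and $C_g$ have isogenous Jacobians. Thus $f=g$, which proves (1).

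The sphere $S^n$ is the real locus of a smooth quadric, which has no cohomology in the odd degree $n$. By \eqref{eqn:const}, a regular map $S^n\to X_f(\bR)$ has degree $0$. Since the degree is injective on $\pi_n(\RP^n)=\bZ$, this proves (2).
\end{proof}

\section{Blowups}
\label{sect:blow}

The remaining manifolds in Theorem~\ref{thm:main} are real blowups, and we vary the center.

\begin{theorem}
\label{thm:blow}
Let $Y$ be a smooth projective rational variety of dimension $n\ge3$, and $E$ a vector bundle of rank $2$ on $Y$. Let $B\subset Y(\bR)$ be the zero set of a $C^\infty$ section $\sigma$ of $E(\bR)$ which is transverse to the zero section. Assume that $B\neq\emptyset$. Then the blowup $M$ of $Y(\bR)$ along $B$ has a continuum of pairwise nonisomorphic rational models.
\end{theorem}

\subsection*{Geometry}
Fix a projective embedding of $Y$. Let $P\to Y$ be the bundle of lines in $E^\vee$, and $L_k=\cO_P(1)\otimes\cO_Y(2k)$, so that
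\[
\rH^0(P,L_k)=\rH^0(Y,E(2k)).
\]
A section $s$ defines a hypersurface $X_s\subset P$. If $X_s$ is smooth, then it is the blowup of $Y$ along the smooth zero scheme of $s$, and thus rational. In the same way, a $C^\infty$ section of $E(\bR)$ defines a hypersurface in $P(\bR)$. This is nonsingular exactly when the section is transverse, and is then the blowup of $Y(\bR)$ along the zero set.

We view $\rH^0(Y,E(2k))$ as a space of sections of $E(\bR)$, dividing by the $k$-th power of the sum of the squares of the coordinates. These spaces increase with $k$. We call their elements {\em algebraic} sections. By the Weierstrass theorem, algebraic sections are dense in the $C^\infty$ topology. The approximation can be made to preserve a finite jet at a given point, since this is a finite set of linear conditions.

For smooth $X_s$, let
\[
V_s:=\ker\left(\rH^n(X_s,\bQ)\to\rH^{n+2}(P,\bQ)\right)
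\]
be the vanishing cohomology.

\subsection*{An odd vanishing cycle}

\begin{proposition}
\label{prop:cusp}
For all sufficiently large $k$, there is a nonempty open subset $\Omega$ of the real vector space $\rH^0(P,L_k)$ such that, for $s\in\Omega$, $X_s$ is a rational model of $M$ and $V_s$ satisfies {\rm (E2)}.
\end{proposition}

\begin{proof}
{\em Step 1: a cusp.}
After a small isotopy of $B$, we may assume that $\sigma$ is algebraic. Near a point $o\in B$, choose a real analytic frame of $E(\bR)$ and real analytic coordinates
\[
(u,v,w)\in\bR\times\bR^{n-2}\times\bR
\]
such that $\sigma=(u,w)$ and the chart contains the box $|u|,|v|,|w|\le1$. Choose $C^\infty$ functions
\begin{itemize}
\item $\chi(v)\ge0$, vanishing exactly for $|v|\le 1/10$;
\item $\rho(v)\in[0,1/8)$, equal to $|v|^2$ for $|v|\le1/10$ and to $0$ for $|v|\ge1/3$;
\item $\theta(u,v,w)\in[0,1]$, supported in the interior of the box and equal to $1$ for $|u|,|v|,|w|\le1/2$.
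\end{itemize}
For $\epsilon\in[0,1]$, put
\[
h_\epsilon=u^3+(\epsilon+\chi(v))u-\rho(v),\qquad
\sigma_\epsilon=(\theta h_\epsilon+(1-\theta)u,\ w),
\]
and extend $\sigma_\epsilon$ by $\sigma$ outside the box. We have $\sigma_\epsilon=\sigma'+\epsilon\sigma''$, with $\sigma',\sigma''$ independent of $\epsilon$.

Where $|u|\ge1/2$ or $|v|\ge1/3$, the first component of $\sigma_\epsilon$ is $u$ times a positive function. Moreover, $h_\epsilon$ is strictly increasing in $u$, and $h_\epsilon=\partial_uh_\epsilon=0$ only for $\epsilon=0$, $u=0$, $v=0$. It follows that $\sigma_\epsilon$ is transverse, except at $o$ for $\epsilon=0$. For $\epsilon>0$, its zero set is obtained from $B$ by replacing $\{u=w=0\}$ with the graph of a compactly supported smooth function $u(v)$, and is isotopic to $B$.

\smallskip
{\em Step 2: approximation.}
Choose algebraic sections $s',s''$ which are $C^4$-close to $\sigma',\sigma''$ and have the same $3$-jets at $o$. Put $s_\epsilon=s'+\epsilon s''$. Let $\lambda$ be the fiber coordinate on $P$ given by the covector $(1,\lambda)$, and let $\tilde o$ be the point $\lambda=0$ over $o$. On a fixed small neighborhood of $\tilde o$, with coordinates $\xi=(u,v,w,\lambda)$, the equation of $X_{s_\epsilon}$ is
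\begin{equation}
\label{eqn:local}
u^3+\epsilon u-|v|^2+\lambda w+R'+\epsilon R''=0.
\end{equation}
Here $R',R''$ are analytic, small in the $C^4$-norm, and vanish to order at least $4$ at $\tilde o$.

At real points, the gradient of the polynomial part has norm at least $\kappa(|\xi|^2+\epsilon)$, for a fixed $\kappa>0$. The gradient of $R'+\epsilon R''$ is bounded by a small multiple of $|\xi|^3$. Thus \eqref{eqn:local} has no real singular points in this neighborhood, for $0<\epsilon\le1$. By Step 1 and compactness, there are none outside it either, if the approximation is close enough.

By Ehresmann's theorem, the manifolds $X_{s_\epsilon}(\bR)$, for $0<\epsilon\le1$, are all diffeomorphic. For $\epsilon=1$, the section is $C^1$-close to the transverse section $\sigma_1$. Hence they are diffeomorphic to $M$.

\smallskip
{\em Step 3: the cycle.}
After a real linear change of variables,
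\[
-|v|^2+\lambda w=\sum_{j=1}^n e_jz_j^2,\qquad e_j=\pm1.
\]
Substitute $u=\epsilon^{1/2}U$ and $z_j=\epsilon^{3/4}Z_j$ in \eqref{eqn:local}, and divide by $\epsilon^{3/2}$. As $\epsilon\to0$, the equation converges, uniformly on compact subsets of $\bC^{n+1}$, to that of the smooth hypersurface
\[
U^3+U+\sum e_jZ_j^2=0.
\]
Choose $\zeta_j\in\bC$ with $e_j\zeta_j^2=-i$. This hypersurface contains the $n$-sphere
\[
\{U=i\tau,\ Z_j=\zeta_jr_j\ :\ 0\le\tau\le1,\ r\in\bR^n,\ |r|^2=\tau(1-\tau^2)\}.
\]
The only real point of the sphere is the origin. Its tangent space there is $\bigoplus\bR\zeta_j$, and the $\zeta_j$ are not real, so it is transverse to the real locus of the hypersurface.

Therefore, for small $\epsilon>0$ and $s=s_\epsilon$, the smooth locus of $X_s(\bC)$ contains a sphere $\delta$ which lies in a coordinate ball of $P(\bC)$ and meets $X_s(\bR)$ transversally in one point. The section $s$ lies in $\rH^0(P,L_k)$ for all large $k$. The existence of $\delta$ and the diffeomorphism type of $X_s(\bR)$ persist under small perturbations in this space. Since $L_k$ is very ample for large $k$, the perturbations with smooth $X_s$ form a nonempty open set $\Omega$. For these, $\delta$ is null-homologous in $P(\bC)$, so its Poincar\'e dual lies in $V_s$; and it is odd on $[X_s(\bR)]$.
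\end{proof}

\subsection*{Variation of the Hodge structure}
Choose a real Lefschetz pencil in $|L_k|$ meeting $\Omega$. We recall that the intersection form polarizes $V_s$, up to sign, that $V_s$ is spanned by the vanishing cycles of the pencil, and that the monodromy representation on $V_s$ is absolutely irreducible, see \cite[Section 5]{Del} and \cite[Chapters 2 and 3]{Voi}. By Proposition~\ref{prop:cusp} and \eqref{eqn:arnold}, $V_s\neq0$.

\begin{lemma}
\label{lemm:vary}
For sufficiently large $k$, every simple Hodge structure is a constituent of $V_s$ for at most countably many smooth members of the pencil.
\end{lemma}

\begin{proof}
We first check that the monodromy group is infinite. For odd $n$, it contains a nontrivial transvection. Let $n$ be even, and suppose that it is finite. By irreducibility, the intersection form is then proportional to an invariant positive definite form. On the other hand, for large $k$ we can prescribe jets of high order at a point, so some member of $|L_k|$ has an isolated singularity
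\[
z_0^3+z_1^7+z_2^2+\dots+z_n^2=0.
\]
Its Milnor lattice is unimodular, of signature $(2,10)$ up to sign \cite{AGV}. It maps isometrically into the vanishing cohomology of a nearby smooth member, which is therefore indefinite, a contradiction.

Let $\Delta$ be the universal cover of the complex curve parametrizing smooth members of the pencil. Over $\Delta$, we identify all $V_s$ with one vector space $V$. Fix a simple polarized Hodge structure $H$ of weight $n$. There are countably many nonzero $\bQ$-linear maps $\beta:H\to V$. For each of them, the set of points where $\beta$ is a morphism of Hodge structures is an analytic subset of $\Delta$. It suffices to show that it is not all of $\Delta$.

Suppose that it is. Then, at a fixed point of $\Delta$, all monodromy translates of $\beta$ are Hodge classes in $\mathrm{Hom}(H,V)$. They lie in a common lattice and have the same norm for the polarization, which is definite on Hodge classes. Hence they are finite in number. The vectors in $V$ with finite orbit thus form a nonzero invariant subspace, which must be $V$. This forces the monodromy group to be finite, a contradiction.
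\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
The members of the pencil lying in $\Omega$ include a real interval. By Proposition~\ref{prop:cusp} and Lemma~\ref{lemm:vary}, Corollary~\ref{coro:count} applies to them.
\end{proof}

\subsection*{Examples}

\begin{corollary}
\label{coro:blowups}
The following manifolds have a continuum of pairwise nonisomorphic rational models:
\begin{enumerate}
\item $\RP^{2m}$, for $m\ge2$;
\item $F\times M$, where $F$ is a nonorientable closed surface and $M$ is a manifold of positive dimension with a rational model.
\end{enumerate}
\end{corollary}

\begin{proof}
The Weil restriction $Y_m=\mathrm R_{\bC/\bR}\bP^m$ is a rational model of $\bC\bP^m$. The Weil restriction of $\cO(d)$ is a vector bundle $E_d$ of rank $2$ on $Y_m$.

For (1), take $Y=Y_m$, $E=E_1$, and the section given by the coordinate $z_0$. The dual of $E(\bR)$ is the real bundle underlying the tautological line bundle, so that
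\[
P(\bR)=(\bC^{m+1}\setminus0)/\bR^\times=\RP^{2m+1}.
\]
The blowup of $\bC\bP^m$ along $\{z_0=0\}$ is the hyperplane $\mathrm{Re}(z_0)=0$, i.e., $\RP^{2m}$.

For (2), note that $F$ is the blowup of $S^2=Y_1(\bR)$ in $d\ge1$ points, which are the zeros of a transverse section of $E_d(\bR)$. Take the product of $Y_1$ with a rational model of $M$, and the pullback of $E_d$.

In both cases, Theorem~\ref{thm:blow} applies.
\end{proof}

By Comessatti's theorem, Corollaries~\ref{coro:products} and \ref{coro:blowups} cover all surfaces $F$ with a rational model. Together with Theorem~\ref{thm:odd}, and with \cite{BH} for uniqueness in dimension two, this proves Theorem~\ref{thm:main}.

\begin{thebibliography}{AKMW02}

\bibitem[AGV88]{AGV}
V.~I. Arnold, S.~M. Gusein-Zade, and A.~N. Varchenko.
\newblock {\em Singularities of differentiable maps. Vol. II}.
\newblock Birkh\"auser, Boston, 1988.

\bibitem[AKMW02]{AKMW}
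D.~Abramovich, K.~Karu, K.~Matsuki, and J.~W{\l}odarczyk.
\newblock Torification and factorization of birational maps.
\newblock {\em J. Amer. Math. Soc.}, 15(3):531--572, 2002.

\bibitem[AO95]{AO}
H.~Ahmad and J.~Ohm.
\newblock Function fields of {P}fister neighbors.
\newblock {\em J. Algebra}, 178(2):653--664, 1995.

\bibitem[Arn71]{Arn}
V.~I. Arnold.
\newblock Distribution of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms.
\newblock {\em Funct. Anal. Appl.}, 5:169--176, 1971.

\bibitem[Ban25]{Ban}
J.~Banecki.
\newblock Homotopy properties of regular mappings into real retract rational varieties, 2025.
\newblock {\tt arXiv:2505.11203}.

\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real algebraic geometry}.
\newblock Springer-Verlag, Berlin, 1998.

\bibitem[BD18]{BD}
J.~Blanc and A.~Dubouloz.
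\newblock Algebraic models of the {E}uclidean plane.
\newblock {\em \'Epijournal G\'eom. Alg\'ebrique}, 2, 2018.

\bibitem[BH61]{BoHa}
A.~Borel and A.~Haefliger.
\newblock La classe d'homologie fondamentale d'un espace analytique.
\newblock {\em Bull. Soc. Math. France}, 89:461--513, 1961.

\bibitem[BH07]{BH}
I.~Biswas and J.~Huisman.
\newblock Rational real algebraic models of topological surfaces.
\newblock {\em Doc. Math.}, 12:549--567, 2007.

\bibitem[BK91]{BK91}
J.~Bochnak and W.~Kucharz.
\newblock Nonisomorphic algebraic models of a smooth manifold.
\newblock {\em Math. Ann.}, 290(1):1--2, 1991.

\bibitem[BK99]{BK99}
J.~Bochnak and W.~Kucharz.
\newblock The {W}eierstrass approximation theorem for maps between real algebraic varieties.
\newblock {\em Math. Ann.}, 314(4):601--612, 1999.

\bibitem[BW23]{BW}
O.~Benoist and O.~Wittenberg.
\newblock Intermediate {J}acobians and rationality over arbitrary fields.
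\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 56(4):1029--1084, 2023.

\bibitem[CG72]{CG}
C.~H. Clemens and P.~A. Griffiths.
\newblock The intermediate {J}acobian of the cubic threefold.
\newblock {\em Ann. of Math. (2)}, 95:281--356, 1972.

\bibitem[Com14]{Com}
A.~Comessatti.
\newblock Sulla connessione delle superficie razionali reali.
\newblock {\em Ann. Mat. Pura Appl.}, 23:215--283, 1914.

\bibitem[CTT24]{CTT}
T.~Ciurca, S.~Tanimoto, and Yu. Tschinkel.
\newblock Intermediate {J}acobians and linearizability, 2024.
\newblock arXiv preprint.

\bibitem[Del74]{Del}
P.~Deligne.
\newblock La conjecture de {W}eil. {I}.
\newblock {\em Publ. Math. IH\'ES}, 43:273--307, 1974.

\bibitem[DK00]{DK}
A.~Degtyarev and V.~Kharlamov.
\newblock Topological properties of real algebraic varieties: du c\^ot\'e de chez {R}okhlin.
\newblock {\em Russian Math. Surveys}, 55(4):735--814, 2000.

\bibitem[HT12]{HT12}
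B.~Hassett and Yu. Tschinkel.
\newblock Spaces of sections of quadric surface fibrations over curves.
\newblock In {\em Compact moduli spaces and vector bundles}, volume 564 of {\em Contemp. Math.}, pages 227--249. Amer. Math. Soc., 2012.

\bibitem[HT21]{HT-cycle}
B.~Hassett and Yu. Tschinkel.
\newblock Cycle class maps and birational invariants.
\newblock {\em Commun. Pure Appl. Math.}, 74(12):2675--2698, 2021.

\bibitem[Kol98]{Kol}
J.~Koll\'ar.
\newblock The {N}ash conjecture for threefolds.
\newblock {\em Electron. Res. Announc. Amer. Math. Soc.}, 4:63--73, 1998.

\bibitem[Lam05]{Lam}
T.~Y. Lam.
\newblock {\em Introduction to quadratic forms over fields}.
\newblock Amer. Math. Soc., Providence, RI, 2005.

\bibitem[Man06]{Man}
F.~Mangolte.
\newblock Real algebraic morphisms on 2-dimensional conic bundles.
\newblock {\em Adv. Geom.}, 6(2):199--213, 2006.

\bibitem[Man13]{Man-survey}
F.~Mangolte.
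\newblock Topologie des vari\'et\'es alg\'ebriques r\'eelles de dimension 3, 2013.
\newblock {\tt arXiv:1306.0234}.

\bibitem[Mil86]{Milne}
J.~S. Milne.
\newblock Jacobian varieties.
\newblock In {\em Arithmetic geometry}, pages 167--212. Springer, New York, 1986.

\bibitem[Oza01]{Ozan}
Y.~Ozan.
\newblock On homology of real algebraic varieties.
\newblock {\em Proc. Amer. Math. Soc.}, 129(11):3167--3175, 2001.

\bibitem[Voi03]{Voi}
C.~Voisin.
\newblock {\em Hodge theory and complex algebraic geometry. {II}}.
\newblock Cambridge University Press, 2003.

\bibitem[Zar00]{Zar}
Yu.~G. Zarhin.
\newblock Hyperelliptic {J}acobians without complex multiplication.
\newblock {\em Math. Res. Lett.}, 7(1):123--132, 2000.

\end{thebibliography}

\end{document}
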